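\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\def\C{\mathbb{C}}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\Ex{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\dist{\operatorname{dist}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{An index for type III product systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}
\vskip 4pt

Arveson's index is defined through units and says nothing about product systems which have none. We attach to every Arveson system an index function $\Phi(\beta)$, determined up to asymptotic equivalence as $\beta\to\infty$. It is additive under tensor products, it is bounded if and only if the system has a unit, and its possible values are exactly the Laplace exponents of driftless subordinators. It can be read off from a quantum Markov semigroup without dilating it, and it is unchanged by amalgamation. Hence an amalgamated product of type III systems is never their tensor product, and the tensor powers of a type III system are mutually non-isomorphic. We also show that no type III system is isomorphic to a proper time change of itself.

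\section{Introduction}

An $E_0$-semigroup of $\B(K)$ is determined up to cocycle conjugacy by its product system \cite{Ar89}, and through dilation every quantum Markov semigroup has a product system as well \cite{Bh}. The basic invariant of a product system is its index, which adds under tensor products and classifies the systems of type I. But the index is built from units, so it carries no information about systems without units, those of type III. Arveson points to this degeneracy when he names the search for computable invariants as the fundamental problem of the subject \cite[Section 3]{Ar4}.

The same limitation appears in the work of Bhat and Mukherjee \cite{BM}. Powers had asked whether a semigroup of block matrices has, as its product system, the tensor product of the systems $\E$ and $\F$ of its two diagonal blocks. Extending Skeide's answer (see \cite{BLS}), Bhat and Mukherjee identified this system as an amalgamated product $\E\otimes_D\F$ over a contractive morphism $D$, and found its index when $D$ comes from a pair of units. Their construction needs no units, but in type III there has been no index to compute. Here we supply one.

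Take two copies of a fibre $\E_T=\E_t\otimes\E_{T-t}$, and let $S_t$ be the unitary on $\E_T\otimes\E_T$ which exchanges the two factors $\E_t$. We show that there is an increasing function $\Phi_\E$ such that for every unit vector $\xi\in\E_T$,
$$\Big\langle \xi\otimes\xi,\ \exp\Big(-\beta\int_0^t\frac{1-S_s}{2}\,ds\Big)\,\xi\otimes\xi\Big\rangle=e^{-t\Phi_\E(\beta)}+o(1)\qquad(t\to0),$$
uniformly in $\beta>0$. It is unique up to the relation $\simeq$ which identifies two functions if both are bounded or if their ratio tends to $1$ at infinity. Our main result is that
$$\Phi_{\E\otimes\F}\simeq\Phi_\E+\Phi_\F,$$
that $\Phi_\E\simeq0$ exactly when $\E$ has a unit, and that the functions which occur are, up to $\simeq$, exactly
$$\beta\mapsto\int_0^\infty(1-e^{-\beta r})\,\nu(dr),\qquad\text{where }\int_0^\infty\min(1,r)\,\nu(dr)<\infty.$$
So $\Phi$ is a homomorphism from the semigroup of all Arveson systems onto an explicit semigroup of growth rates, and it is non-zero precisely where the usual index degenerates.

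Two systems joined by a non-zero morphism have the same index function. Thus $\Phi_{\E\otimes_D\F}\simeq\Phi_\E\simeq\Phi_\F$, and in type III the answer to Powers' question is always negative. A separate argument shows that a type III system determines its own time parameter. Consequently, for \emph{every} $E_0$-semigroup $\alpha$ of type III, the tensor powers of $\alpha$ are mutually non-cocycle conjugate, and so are the semigroups $(\alpha_{\lambda t})_{t\geq0}$, $\lambda>0$.

Earlier work on type III has dealt mainly with particular constructions. The first example is due to Powers \cite{Po}. Tsirelson \cite{Ts} produced a continuum of examples and separated them by their infinitesimal sequences of elementary sets; see also \cite{BS}. Izumi and Srinivasan \cite{IS1} found type III systems which that invariant does not tell apart from type I, and they separated further families by the local algebras of open sets \cite{IS1}, \cite{IS2}. Recently Floricel \cite{Fl}, following a suggestion of Liebscher, obtained type III systems as infinite products of random set systems. Our examples in Section 4 are infinite products too, with Fock factors. The idea of reading a random set from commuting projections of a product system is due to Tsirelson \cite{Ts} and Liebscher \cite{Li}. Their closed sets depend on a unit or a subsystem, whereas the measurable set used here requires no such choice. To produce units we use the product test of quantum information theory, analysed by Harrow and Montanaro \cite{HM} and by Soleimanifar and Wright \cite{SW}. The index function is not a complete invariant, and we have not evaluated it on the examples of \cite{Po} and \cite{Ts}.

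Section 2 introduces asymptotic units, which exist in every Arveson system. In Section 3 we construct the index function and prove that it is additive and detects units (Theorems \ref{exist}, \ref{add} and \ref{faith}). Its range is determined in Section 4 (Theorems \ref{real} and \ref{range}). Time changes and amalgamation are treated in Section 5.

\section{Asymptotic Units}

Hilbert spaces are separable and inner products are linear in the second variable. An Arveson system is a measurable product system in the sense of \cite{Ar03}, the one dimensional system being allowed. We identify $\E_s\otimes\E_t$ with $\E_{s+t}$, write $xy$ for the product of two vectors, and put $\E_0=\C$. A system is spatial if it has a unit, and of type III otherwise. A morphism $D:\E\to\F$ is a family of bounded operators $D_t:\E_t\to\F_t$ with $D_{s+t}=D_s\otimes D_t$. We do not require morphisms to be measurable.

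We use two theorems of Arveson. The first \cite{Ar90} says that every $\E$ is the product system of an $E_0$-semigroup $\alpha$ of some $\B(K)$. This means that
$$\E_t=\{x\in\B(K):\alpha_t(X)x=xX\ \text{ for all }X\},\qquad x^*y=\langle x,y\rangle1.$$
The map $x\otimes h\mapsto xh$ identifies $\E_t\otimes K$ with $K$, and then $\alpha_t(X)=1\otimes X$. Each map $t\mapsto\alpha_t(X)$ is strongly continuous.

A non-zero vector of $\E_T$ is \emph{decomposable} if it is an elementary tensor in $\E_t\otimes\E_{T-t}$ for every $t$. The second theorem \cite[Chapter 6]{Ar03} says that an Arveson system spanned by its decomposable vectors is of type I. It follows that \emph{a system with one decomposable vector is spatial}. Indeed, factors and products of decomposable vectors are decomposable, so their closed spans $\mathcal D_t$ are non-zero and satisfy $\mathcal D_{s+t}=\mathcal D_s\otimes\mathcal D_t$. The projections onto $\mathcal D_t\otimes K\subset K$ decrease with $t$ and so depend measurably on $t$. Hence the theorem applies to the subsystem $\mathcal D$. We also note that a weak limit of elementary tensors is an elementary tensor, since these are characterized by the vanishing of $2\times2$ minors.

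For unit vectors $y,z$ put $d(y,z)=\min_{|c|=1}\|y-cz\|$.

\begin{defn}
An asymptotic unit of $\E$ is a family of unit vectors $x_t\in\E_t$, $t>0$, such that for some $T>0$ and some non-zero $\xi\in\E_T$,
$$\dist(\xi,\,x_t\otimes\E_{T-t})\to0\qquad(t\to0).$$
We put $x_0=1$.
\end{defn}

A normalized unit is an example. The standard fact that the identity of $\B(K)$ is a strong limit of intertwiners gives examples in general.

\begin{lem}\label{asym}
Every Arveson system has an asymptotic unit. Any asymptotic unit $x$ has the following properties.
\begin{enumerate}
\item[(i)] If $x'$ is another one, then $d(x_t,x'_t)\to0$ as $t\to0$.
\item[(ii)] $d(x_{s+t},x_sx_t)\to0$ as $s+t\to0$.
\item[(iii)] For all $T>0$ and $\xi\in\E_T$,
$$\sup_{0\leq s\leq T-t}\dist(\xi,\,\E_s\otimes x_t\otimes\E_{T-s-t})\to0\qquad(t\to0).$$
Also $\dist(h,x_tK)\to0$ for all $h\in K$, whenever $\E$ is realized on $K$ as above.
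\end{enumerate}
\end{lem}
Proof: Fix a realization and a unit vector $\psi\in K$. The projection onto $\E_t\psi$ is $\alpha_t(|\psi\rangle\langle\psi|)$, which tends strongly to $|\psi\rangle\langle\psi|$. So there are unit vectors $y_t\in\E_t$ with $y_t\psi\to\psi$. Then $y_tX\psi=\alpha_t(X)y_t\psi\to X\psi$ for all $X$, that is, the isometries $y_t$ tend strongly to $1$. Hence
$$\|y_{s+t}-y_sy_t\|=\|y_{s+t}\psi-y_sy_t\psi\|\to0,$$
and the projections $q_t=1-y_ty_t^*$ tend strongly to $0$. The predual semigroup of $\alpha$ is strongly continuous, so for $h\in K$ the functionals $\langle h,\alpha_s(\cdot)h\rangle$, $0\leq s\leq T$, form a norm compact set. Therefore $\langle h,\alpha_s(q_t)h\rangle\to0$ uniformly in $s$. For $h=\xi\psi$ this number is the squared distance in (iii). Thus $y$ is an asymptotic unit satisfying (ii) and (iii).

Now let $x$ be any asymptotic unit, with $\xi$ as in the definition. The product of the projections onto $x_t\otimes\E_{T-t}$ and $y_t\otimes\E_{T-t}$ has norm $|\langle x_t,y_t\rangle|$, and it moves $\xi$ by $o(1)$. So $d(x_t,y_t)\to0$. This gives (i) and transfers (ii) and (iii) to $x$. \qed

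\medskip
For $0\leq t\leq T$ define $S_t$ on $\E_T\otimes\E_T$ by
$$S_t(ab\otimes a'b')=a'b\otimes ab',\qquad a,a'\in\E_t,\quad b,b'\in\E_{T-t}.$$
These are commuting self-adjoint unitaries. Let $J$ be the flip of $K\otimes K$ and $\theta_t=\alpha_t\otimes\alpha_t$. On $K\otimes K=(\E_T\otimes\E_T)\otimes(K\otimes K)$ we have
\begin{equation}\label{flip}
S_t\otimes1=J\theta_t(J)=\theta_t(J)J,
\end{equation}
so $S_t$ is strongly continuous in $t$. Put
$$Q_t=\frac{1-S_t}2,\qquad M_t=\int_0^tQ_s\,ds.$$

Let $\xi\in\E_T$ be a unit vector. The joint distributions of the projections $Q_t$ in the state $\xi\otimes\xi$ define a $\{0,1\}$-valued process $(X_t)_{0\leq t\leq T}$, which is continuous in probability. Write $|A|$ for the Lebesgue measure of $A$. The measurable subsets of $[0,T]$ modulo null sets form a complete separable metric space with distance $|A\triangle A'|$. For a partition $\{t_j\}$ of $[0,T]$ take the union of those intervals $[t_j,t_{j+1})$ for which $X_{t_j}=1$. As the mesh tends to $0$, these random sets are Cauchy in mean.

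\begin{defn}
Their limit $A(\xi)\subset[0,T]$ is called the flip set of $\xi$.
\end{defn}

By passing to the limit in Riemann sums, we see that $|A(\xi)\cap[0,t]|$ has the distribution of $M_t$ in the state $\xi\otimes\xi$. In what follows, the total variation distance of two laws is the supremum of their difference over all events.

\begin{lem}\label{sets}
Let $\xi,\eta$ be unit vectors. In (ii) and (iii) the sets $A(\xi)$ and $A(\eta)$ are taken to be independent.
\begin{enumerate}
\item[(i)] For $\xi,\eta\in\E_T$, the laws of $A(\xi)$ and $A(\eta)$ are within $2d(\xi,\eta)$ in total variation.
\item[(ii)] For $\xi\in\E_s$ and $\eta\in\E_t$, the set $A(\xi\eta)$ has the law of $A(\xi)\cup(s+A(\eta))$.
\item[(iii)] For $\xi\in\E_T$ and $\eta\in\F_T$, the flip set of $\xi\otimes\eta$ in the system $\E\otimes\F$ has the law of $A(\xi)\triangle A(\eta)$.
\item[(iv)] For $\xi\in\E_T$ and an asymptotic unit $x$, the total variation distance between $A(\xi)\cap[0,t]$ and $A(x_t)$ tends to $0$ with $t$. Moreover $\Ex|A(x_t)|=o(t)$.
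\end{enumerate}
\end{lem}
Proof: It suffices to check (i)--(iii) on finite dimensional distributions, total variation being lower semicontinuous under weak convergence. The expectations of a projection in the states $\xi\otimes\xi$ and $\eta\otimes\eta$ differ by at most $d(\xi\otimes\xi,\eta\otimes\eta)\leq2d(\xi,\eta)$. This gives (i). In (ii), $S_r$ acts as $S_r\otimes1$ for $r\leq s$ and as $S_s\otimes S_{r-s}$ for $r\geq s$, and $S_s$ fixes $\xi\otimes\xi$. In (iii), the flip $S_r$ of $\E\otimes\F$ is the tensor product of those of $\E$ and $\F$.

By Lemma \ref{asym}(iii) there are unit vectors $\eta_t$ with $\|\xi-x_t\eta_t\|\to0$. So the first part of (iv) follows from (i) and (ii). The second part follows from the first, since $|A(x_t)|/t\leq1$ and $M_t/t\to0$ strongly. \qed

\section{The Index Function}

\begin{defn}
For non-decreasing functions $\Phi,\Psi:(0,\infty)\to[0,\infty)$ we write $\Phi\simeq\Psi$ if both are bounded, or if both are unbounded and $\Phi(\beta)/\Psi(\beta)\to1$ as $\beta\to\infty$.
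\end{defn}

An equivalent condition is
\begin{equation}\label{equiv}
\sup_{\beta>0}\big|e^{-t\Phi(\beta)}-e^{-t\Psi(\beta)}\big|\to0\qquad(t\to0).
\end{equation}
To obtain (\ref{equiv}), treat bounded and large $\beta$ separately. For the converse, if $\Phi$ is unbounded, take $t=1/\Phi(\beta)$. In particular $\simeq$ is compatible with addition.

\begin{thm}\label{exist}
For every Arveson system $\E$ there is a non-decreasing function $\Phi$, unique up to $\simeq$, such that for every asymptotic unit $x$,
\begin{equation}\label{index}
\sup_{\beta>0}\Big|\Ex\,e^{-\beta|A(x_t)|}-e^{-t\Phi(\beta)}\Big|\to0\qquad(t\to0).
\end{equation}
The same holds with $\langle\xi\otimes\xi,e^{-\beta M_t}\xi\otimes\xi\rangle$ in place of the expectation, for every unit vector $\xi$ of every fibre.
\end{thm}
Proof: Uniqueness is (\ref{equiv}). Fix a unit vector $\xi\in\E_1$ and put
$$Z_t(\beta)=\Ex\exp\big(-\beta|A(\xi)\cap[0,t]|\big),\qquad t\geq0.$$
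By Lemma \ref{sets}(iv), all the quantities in the statement differ from $Z_t(\beta)$ by $o(1)$, uniformly in $\beta$. So it is enough to treat $Z_t$. By Lemma \ref{asym}(ii) and Lemma \ref{sets},
\begin{equation}\label{mult}
\sup_{\beta>0}|Z_{s+t}(\beta)-Z_s(\beta)Z_t(\beta)|\to0\qquad(s+t\to0).
\end{equation}
The function $Z$ is continuous and non-increasing in each variable, and $Z_0=1$. Let $\ell(\beta)$ be the least $t\in(0,1]$ with $Z_t(\beta)=e^{-1}$, and put $\ell(\beta)=1$ if there is none. Then $\Phi=1/\ell$ is non-decreasing.

Let $t_n\to0$ and let $\beta_n$ be arbitrary. We must show that $Z_{t_n}(\beta_n)-e^{-t_n\Phi(\beta_n)}\to0$. Passing to subsequences leaves two cases.

Suppose that $\inf_n\ell(\beta_n)>0$. For each fixed $k$, (\ref{mult}) gives
$$Z_{t_n}(\beta_n)^k=Z_{kt_n}(\beta_n)+o(1)\geq e^{-1}+o(1).$$
Hence $Z_{t_n}(\beta_n)\to1$, and also $e^{-t_n\Phi(\beta_n)}\to1$.

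Suppose that $\ell(\beta_n)\to0$, and put $z_n(u)=Z_{u\ell(\beta_n)}(\beta_n)$. Then $z_n(1)=e^{-1}$ for large $n$, so (\ref{mult}) gives $z_n(u)\to e^{-u}$ for all rational $u\geq0$. The functions $z_n$ are monotone with values in $[0,1]$, so the convergence is uniform on $[0,\infty)$. Now take $u=t_n\Phi(\beta_n)$. \qed

\begin{defn}
The class of $\Phi$ is called the index function of $\E$, and is denoted by $\Phi_\E$.
\end{defn}

For the rescaled system $\E^\lambda_t=\E_{\lambda t}$ the definition gives $\Phi_{\E^\lambda}(\beta)\simeq\lambda\Phi_\E(\beta/\lambda)$. Reversing the order of multiplication preserves asymptotic units, by Lemma \ref{asym}(iii), and reflects flip sets. So it does not change $\Phi_\E$, and it does not matter which of the two customary orders is used for the product system of a semigroup.

\begin{prop}\label{morph}
If there is a non-zero morphism $D:\E\to\F$, then $\Phi_\E\simeq\Phi_\F$.
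\end{prop}
Proof: The partial isometries $V_t$ in the polar decompositions of the $D_t$ form a non-zero morphism. Choose $T$ and a unit vector $\xi$ with $V_T^*V_T\xi=\xi$. As $V_T=V_t\otimes V_{T-t}$, the operator $V_T\otimes V_T$ intertwines the flips $S_t$ of the two systems. So $A(\xi)$ and $A(V_T\xi)$ have the same law. By Theorem \ref{exist}, one vector determines the index function. \qed

\medskip
The flip set of a tensor product is a symmetric difference, so additivity depends on showing that little cancellation takes place. Since $\beta$ is unbounded, the cancellation must be small compared with the sizes of the sets. We use the inequality
\begin{equation}\label{rel}
0\leq e^{-\beta m}-e^{-\beta m'}\leq\frac{m'-m}{m'}\qquad(0\leq m\leq m',\ \beta>0),
\end{equation}
with $0/0=0$. It follows from $y^c\leq cy+1-c$ for $y,c\in[0,1]$.

\begin{thm}\label{add}
For all Arveson systems $\E$ and $\F$, $\ \Phi_{\E\otimes\F}\simeq\Phi_\E+\Phi_\F$.
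\end{thm}
Proof: Let $x,y$ be asymptotic units of $\E,\F$. By Lemma \ref{asym}(iii), $x_t\otimes y_t$ is an asymptotic unit of $\E\otimes\F$. Take $A=A(x_t)$ and $A'=A(y_t)$ independent, and put
$$h(A,A')=\frac{2|A\cap A'|}{|A|+|A'|}\in[0,1].$$
By (\ref{rel}), for all $\beta$,
$$\big|\Ex\,e^{-\beta|A\triangle A'|}-\Ex\,e^{-\beta|A|}\;\Ex\,e^{-\beta|A'|}\big|\leq\Ex\,h(A,A').$$
In view of Lemma \ref{sets}(iii), it remains to show that the right side tends to $0$ with $t$.

Let $R_s$ be the rotation of $[0,t)$ by $s$ modulo $t$. By Lemma \ref{sets}(ii), $R_sA(x_{t-s}x_s)$ has the law of $A(x_sx_{t-s})$. Both products are close to $x_t$ by Lemma \ref{asym}(ii). So there are numbers $\varepsilon_t\to0$ such that the laws of $R_sA$ and $A$ are within $\varepsilon_t$ in total variation for all $s$. Since $\int_0^t|R_sA\cap A'|\,ds=|A||A'|$,
$$\Ex\,h(A,A')\leq\varepsilon_t+\frac1t\int_0^t\Ex\,h(R_sA,A')\,ds\leq\varepsilon_t+\frac{2\,\Ex|A|}t.$$
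This tends to $0$ by Lemma \ref{sets}(iv). \qed

\medskip
To recover a unit from a bounded index function we need an estimate which does not depend on the number of tensor factors. The first such estimate is due to Harrow and Montanaro \cite{HM}. The following version and its proof are due to Soleimanifar and Wright \cite{SW}. We include the proof because our spaces are infinite dimensional.

\begin{lem}\label{test}
Let $\xi\in H_1\otimes\cdots\otimes H_n$ be a unit vector. Let $p(\xi)$ be the squared norm of the projection of $\xi\otimes\xi$ onto the vectors which are fixed, for each $i$, by the exchange of the two copies of $H_i$. Let $\omega(\xi)$ be the supremum of $|\langle\xi,\eta_1\otimes\cdots\otimes\eta_n\rangle|^2$ over unit vectors $\eta_i$. Then $p(\xi)\leq(2+\omega(\xi)^2)/3$.
\end{lem}
Proof: For $n=1$ both sides equal $1$. For $n>1$ take a Schmidt decomposition $\xi=\sum_i\sqrt{\lambda_i}\,a_i\otimes b_i$ with $a_i\in H_1$ and $\lambda_1\geq\lambda_2\geq\cdots$. Symmetrizing $\xi\otimes\xi$ in $H_1$ gives
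$$\sum_i\lambda_i(a_i\otimes a_i)\otimes(b_i\otimes b_i)+\sum_{i<j}\sqrt{\lambda_i\lambda_j}\;\frac{a_i\otimes a_j+a_j\otimes a_i}{\sqrt2}\otimes\frac{b_i\otimes b_j+b_j\otimes b_i}{\sqrt2}.$$
The vectors in $H_1\otimes H_1$ here are orthonormal, so
$$p(\xi)\leq\lambda_1^2p(b_1)+\sum_{i>1}\lambda_i^2+\sum_{i<j}\lambda_i\lambda_j.$$
Now $\omega(\xi)\geq\lambda_1\omega(b_1)$ and $\sum_{i>1}\lambda_i^2\leq\sum_{i<j}\lambda_i\lambda_j$. The induction hypothesis for $b_1$ therefore gives
$$p(\xi)\leq\frac{\omega(\xi)^2}3+\frac23\sum_i\lambda_i^2+\frac43\sum_{i<j}\lambda_i\lambda_j=\frac{\omega(\xi)^2+2}3.$$
\qed

\begin{thm}\label{faith}
An Arveson system $\E$ is spatial if and only if $\Phi_\E$ is bounded.
\end{thm}
Proof: The flip sets of a normalized unit are empty, so $\Phi_\E\simeq0$ if $\E$ is spatial.

Suppose that $\Phi_\E$ is bounded. Letting $\beta\to\infty$ in (\ref{index}) gives $\Pr(|A(x_t)|=0)\to1$. Fix $T$ for which this probability is at least $3/4$, and put $\xi=x_T$. The probability is the squared norm of the projection of $\xi\otimes\xi$ onto $\ker M_T$. By strong continuity, vectors in $\ker M_T$ are fixed by every $S_t$.

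A partition $0=t_0<\cdots<t_n=T$ factorizes $\E_T$, and $S_{t_{i-1}}S_{t_i}$ exchanges the two copies of the $i$-th factor. So $p(\xi)\geq3/4$, and Lemma \ref{test} gives $\omega(\xi)\geq1/2$. Thus for every partition there is a unit vector $\eta$ which is a product along that partition and has $\langle\xi,\eta\rangle\geq1/2$. Direct the partitions by refinement and take a weak cluster point of these vectors. It is non-zero, and it is an elementary tensor at every $t$. So it is decomposable, and $\E$ is spatial. \qed

\medskip
It is a theme of \cite{BM} that properties of a product system should be visible before any dilation is carried out. The index function has this feature. Let $\tau$ be a quantum Markov semigroup of $\B(H)$, that is, a pointwise $\sigma$-weakly continuous semigroup of normal unital completely positive maps. Its Arveson system is that of its minimal dilation (\cite{Bh}, \cite[Chapter 8]{Ar03}), and it is generated by the inclusion system of $\tau$ \cite[Theorem 13]{BM}. Let $N$ be the projection of $H\otimes H$ onto the antisymmetric tensors. Let $\sigma^\beta$ be the semigroup obtained by adding the bounded map
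$$X\mapsto-\tfrac\beta2(NX+XN)$$
to the generator of $\tau\otimes\tau$. It describes two independent copies of the dynamics, killed at rate $\beta$ while they are antisymmetric.

\begin{prop}\label{semi}
Let $\E$ be the Arveson system of $\tau$ and let $\psi\in H$ be a unit vector. Then
$$\sup_{\beta>0}\Big|\big\langle\psi\otimes\psi,\sigma_t^\beta(1)\,\psi\otimes\psi\big\rangle-e^{-t\Phi_\E(\beta)}\Big|\to0\qquad(t\to0).$$
Hence $\E$ is of type III if and only if this inner product tends to $0$ as $\beta\to\infty$, for every $t>0$.
\end{prop}
Proof: Let $\alpha$ on $\B(K)$ be the minimal dilation and let $P$ be the projection onto $H$. As $\alpha_t(P)\geq P$, we have $P\alpha_t(X)P=\tau_t(PXP)$ for all $X\in\B(K)$. Put $\tilde N=(1-J)/2$. By (\ref{flip}) the projections $\theta_s(\tilde N)$ commute with each other and with $J$. Set
$$c_t=\exp\Big(-\frac\beta2\int_0^t\theta_s(\tilde N)\,ds\Big).$$
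Differentiating $c_s\theta_t(X)c_s$ in $s$ shows that $X\mapsto c_t\theta_t(X)c_t$ solves the Duhamel equation for the perturbation of $\theta$ by $-\frac\beta2(\tilde NX+X\tilde N)$. Since $\tilde N$ commutes with $P\otimes P$, compression to $H\otimes H$ takes the resulting Dyson series, term by term, to that of $\sigma^\beta$. So $\sigma^\beta_t(1)$ is the compression of $c_t^2$.

On symmetric tensors $\theta_s(\tilde N)$ agrees with $Q_s\otimes1$. The inner product therefore equals $\langle\psi\otimes\psi,(e^{-\beta M_t}\otimes1)\psi\otimes\psi\rangle$. By Lemma \ref{asym}(iii) this is $\Ex\,e^{-\beta|A(x_t)|}+o(1)$, uniformly in $\beta$. The last assertion follows from Theorem \ref{faith}, because the inner product is non-increasing in $t$ and in $\beta$. \qed

\section{Range of the Index Function}

By a L\'evy measure we mean a positive measure $\nu$ on $(0,\infty)$ with $\int\min(1,r)\,\nu(dr)<\infty$. Its Laplace exponent is
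$$\Lambda_\nu(\beta)=\int(1-e^{-\beta r})\,\nu(dr).$$
Examples are $c\beta^\gamma$ and $c\log(1+\beta)$, where $c>0$ and $0<\gamma<1$.

\begin{thm}\label{real}
For every L\'evy measure $\nu$ there is an Arveson system $\E$ with $\Phi_\E\simeq\Lambda_\nu$.
\end{thm}
Proof: If $\nu$ is finite, any spatial system will do, so let $\nu$ be infinite. Discard its part on $[1,\infty)$, and spread the mass at each $r<1$ uniformly over $[r,r+r^2]$. Spreading increases $1-e^{-\beta r}$ by at most $r$, so both operations change $\Lambda_\nu$ by a bounded function. We may therefore assume that $\nu(dr)=g(r)\,dr$, where $g$ lives on $(0,2)$, $\int g=\infty$ and $\int rg(r)\,dr<\infty$. Cutting $(0,2)$ into consecutive intervals from the right, write $g=\sum_{k\geq1}g_k$ with $\int g_k=1/k$. The numbers $b_k=\int rg_k(r)\,dr$ are summable.

\emph{The system.} Let $\Gamma_t=\bigoplus_{n\geq0}L^2(\{0<u_1<\cdots<u_n<t\})$ be the Fock system of index one, with vacuum $\Omega$. Define two-particle vectors $w^k_t(u,v)=g_k(v-u)^{1/2}$, $0<u<v<t$, and put
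$$m_k(t)=\|w_t^k\|^2=\int(t-r)_+\,g_k(r)\,dr,\qquad\xi^k_t=\frac{\Omega+w_t^k}{\sqrt{1+m_k(t)}}.$$
Since $t/k-b_k\leq m_k(t)\leq t/k$,
\begin{equation}\label{over}
\begin{split}
1\geq\langle\xi^k_{s+t},\xi^k_s\xi^k_t\rangle&=\frac{1+m_k(s)+m_k(t)}{\sqrt{(1+m_k(s+t))(1+m_k(s))(1+m_k(t))}}\\
&\geq\big((1+2b_k)(1+st/k^2)\big)^{-1/2}\geq1-b_k-st/k^2.
\end{split}
\end{equation}
Let $\E_t$ be the infinite tensor product of copies of $\Gamma_t$ with reference sequence $(\xi^k_t)_k$. By (\ref{over}), the sequences $(\xi^k_{s+t})_k$ and $(\xi^k_s\xi^k_t)_k$ are equivalent in the sense of von Neumann \cite{vN}, so they define the same space. Hence multiplication factor by factor gives associative unitaries $\E_s\otimes\E_t\to\E_{s+t}$. Give $\E$ the Borel structure generated by the sections
$$\eta^1_t\otimes\cdots\otimes\eta^n_t\otimes\xi_t^{n+1}\otimes\xi_t^{n+2}\otimes\cdots,$$
where the $\eta^k$ run through a countable total family of Borel sections of $\Gamma$. The matrix coefficients of the multiplication are convergent products of Borel functions, so $\E$ is an Arveson system.

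Put $x_t=\bigotimes_k\xi_t^k$. By (\ref{over}) and dominated convergence, $\langle x_1,x_tx_{1-t}\rangle\to1$ as $t\to0$. So $x$ is an asymptotic unit.

\emph{The flip set of one factor.} Fix $t$ and $k$, and write $w=w_t^k$ and $m=m_k(t)$. The flips preserve the total particle number in $\Gamma_t\otimes\Gamma_t$. So the law of $A_k=A(\xi^k_t)$ is a mixture of the laws coming from
$$\Omega\otimes\Omega,\qquad w\otimes\Omega+\Omega\otimes w,\qquad w\otimes w,$$
with weights proportional to $1$, $2m$ and $m^2$. The two-particle space of $\Gamma_t\otimes\Gamma_t$ is $L^2(\{u<v\},\C^2\otimes\C^2)$, where the basis $e_1,e_2$ of $\C^2$ records the copy in which a particle lies. The flip $S_s$ exchanges $e_1$ and $e_2$ for each particle to the left of $s$. With $e_\pm=(e_1\pm e_2)/\sqrt2$, the middle vector is
$$w(u,v)(e_1\otimes e_1+e_2\otimes e_2)=w(u,v)(e_+\otimes e_++e_-\otimes e_-).$$
On the first term on the right $S_s=1$, and on the second $S_s=-1$ exactly when $u<s<v$. So the law of $A_k$ is the sum of a mass $(1+m)^{-1}$ at the empty set, the measure $(1+m)^{-2}g_k(v-u)\,du\,dv$ on intervals $(u,v)$, and a positive remainder.

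Compare this with a Poisson family of intervals with intensity $g_k(v-u)\,du\,dv$ on $\{0<u<v<t\}$. It is empty with probability $e^{-m}$, and consists of the single interval $(u,v)$ with density $e^{-m}g_k(v-u)$. The law of its symmetric difference thus has mass at least $(1-m)+m(1-2m)$ in common with the law of $A_k$. So these two laws are within $2m^2\leq2t^2/k^2$ in total variation.

\emph{The flip set of $x_t$.} Let $x^{(n)}$ be defined like $x$, with the first $n$ factors omitted. By Lemma \ref{sets}(iii), $A(x_t)$ has the law of $A_1\triangle\cdots\triangle A_n\triangle A(x_t^{(n)})$, with independent terms. By (\ref{over}), $\|x^{(n)}_t-x^{(n)}_sx^{(n)}_{t-s}\|\to0$ as $n\to\infty$, uniformly in $s$. As $Q_s$ annihilates the tensor square of $x^{(n)}_sx^{(n)}_{t-s}$, we get $\Ex|A(x^{(n)}_t)|\to0$.

Let $\{I_j\}$ be a Poisson family of intervals with intensity $g(v-u)\,du\,dv$ on $\{0<u<v<t\}$. Its total length $L=\sum_j|I_j|$ has finite mean. Let $O$ be the set of points covered an odd number of times. Summing the errors over $k\leq n$ and letting $n\to\infty$, we obtain
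\begin{equation}\label{pois}
\big|\Ex\,e^{-\beta|A(x_t)|}-\Ex\,e^{-\beta|O|}\big|\leq\sum_k2t^2/k^2\leq4t^2.
\end{equation}

Let $U$ be the union of all the intervals, and $U_j$ the union of those other than $I_j$. Points covered exactly once lie in $O$, so $L-|O|\leq\sum_j|I_j\cap U_j|$. By (\ref{rel}) and the Mecke equation \cite[Theorem 4.1]{LP},
\begin{align*}
\big|\Ex\,e^{-\beta|O|}-\Ex\,e^{-\beta L}\big|&\leq\Ex\sum_j\frac{|I_j\cap U_j|}L=\Ex\iint_{0<u<v<t}\frac{|(u,v)\cap U|}{v-u+L}\,g(v-u)\,du\,dv\\
&\leq\Ex\int_0^t\frac{r|U|}{r+L}\,g(r)\,dr\leq\int_0^trg(r)\,dr.
\end{align*}
Finally,
$$\Ex\,e^{-\beta L}=\exp\Big(-\int(t-r)_+(1-e^{-\beta r})g(r)\,dr\Big),$$
and the integral differs from $t\Lambda_\nu(\beta)$ by at most $\int\min(r,t)g(r)\,dr$. These two errors and the one in (\ref{pois}) are independent of $\beta$ and tend to $0$ with $t$. So (\ref{index}) holds with $\Phi=\Lambda_\nu$. \qed

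\medskip
For the converse, recall that a Bernstein function is a function on $(0,\infty)$ of the form
\begin{equation}\label{bern}
\varphi(u)=a+bu+\Lambda_\nu(u),
\end{equation}
with $a,b\geq0$ and $\nu$ a L\'evy measure. The triple $(a,b,\nu)$ is unique, and finite pointwise limits of Bernstein functions are Bernstein functions \cite[Chapter 3]{SSV}.

\begin{lem}\label{shape}
Let $\E$ be of type III and let $\Phi>0$ represent $\Phi_\E$.
\begin{enumerate}
\item[(i)] $\Phi(\beta)/\beta\to0$ as $\beta\to\infty$.
\item[(ii)] Every sequence $\beta_n\to\infty$ has a subsequence along which $\Phi(u\beta_n)/\Phi(\beta_n)$ converges to a Bernstein function, locally uniformly in $u>0$.
\item[(iii)] If $\beta_n\to\infty$ and $u_n\to\infty$, then $\limsup_n\dfrac{\Phi(u_n\beta_n)}{u_n\Phi(\beta_n)}\leq1$.
\end{enumerate}
\end{lem}
Proof: Write $L_t=|A(x_t)|$. Let $\beta_n\to\infty$ and put $t_n=1/\Phi(\beta_n)$. Then $t_n\to0$ by Theorem \ref{faith}, and
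\begin{equation}\label{e}
\Ex\exp(-\beta_nL_{t_n})\to e^{-1}.
\end{equation}
By Jensen's inequality, $\liminf_n\beta_n\Ex L_{t_n}\geq1$. As $\Ex L_t=o(t)$, this gives $\beta_nt_n\to\infty$, which is (i).

For (ii), pass to a subsequence along which, for each integer $k\geq1$, the laws of $\beta_nL_{t_n/k}$ converge on $[0,\infty]$. Let $h_k(u)$, $u>0$, be the Laplace transform of the limit. By (\ref{index}),
$$h_k(u)=\lim_n\exp\Big(-\frac{\Phi(u\beta_n)}{k\Phi(\beta_n)}\Big).$$
Since $h_1(1)=e^{-1}$, the function $h_1$ is strictly positive. So the quotients in (ii) converge to $\varphi=-\log h_1$, and $h_k=e^{-\varphi/k}$. Each $k(1-h_k)$ is a Bernstein function, hence so is their limit $\varphi$. Monotonicity makes the convergence locally uniform.

For (iii), put $\beta_n'=u_n\beta_n$. We may assume that the quotient has a limit $\rho\in(0,\infty]$, so that $\Phi(\beta_n')/\Phi(\beta_n)\to\infty$. Fix $R>0$ and $0<\delta<1$, and put $s_n=R/\Phi(\beta_n')$ and $k_n=\lfloor t_n/s_n\rfloor$. Then $k_n\to\infty$ and $k_nR/u_n\to\rho$. By (\ref{index}),
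$$\Pr\big(\beta_n'L_{s_n}\leq(1-\delta)R\big)\leq e^{(1-\delta)R}\,\Ex\exp(-\beta_n'L_{s_n})=e^{-\delta R}+o(1).$$
Consider the intervals $I_j=[js_n,(j+1)s_n]$, $0\leq j<k_n$. By Lemma \ref{asym}(ii),
$$d\big(x_{t_n},\,x_{js_n}x_{s_n}x_{t_n-(j+1)s_n}\big)\to0$$
uniformly in $j$. So each $|A(x_{t_n})\cap I_j|$ has the law of $L_{s_n}$, up to an error in total variation which tends to $0$ uniformly in $j$.

Call $j$ bad if $\beta_n'|A(x_{t_n})\cap I_j|\leq(1-\delta)R$. By Markov's inequality, more than $\delta k_n$ indices are bad with probability at most $e^{-\delta R}/\delta+o(1)$. Outside this event, $\beta_nL_{t_n}\geq(1-\delta)^2k_nR/u_n$. Now (\ref{e}) gives
$$e^{-1}\leq e^{-(1-\delta)^2\rho}+e^{-\delta R}/\delta.$$
Letting $R\to\infty$ and then $\delta\to0$, we get $\rho\leq1$. \qed

\medskip
Part (ii) approximates $\Phi$ by a different Bernstein function at each scale. We join these approximations by taking a concave majorant.

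\begin{thm}\label{range}
For every Arveson system $\E$ there is a L\'evy measure $\nu$ with $\Phi_\E\simeq\Lambda_\nu$.
\end{thm}
Proof: If $\E$ is spatial, take $\nu=0$. Otherwise let $\Phi$ be as in Lemma \ref{shape}. For $\varphi$ as in (\ref{bern}) put
$$\varphi^\sharp(u)=a+bu+\int\min(1,ur)\,\nu(dr).$$
This function is non-negative and concave. Every non-negative concave function on $(0,\infty)$ has this form: minus its second derivative is the image of $r\,\nu(dr)$ under $r\mapsto1/r$. Checking each term separately, we find that for all $R>0$,
\begin{equation}\label{sharp}
\varphi(u)=\int_0^\infty\varphi^\sharp(u/v)\,ve^{-v}\,dv,\qquad\varphi^\sharp(u)\leq\frac{\varphi(Ru)}{1-e^{-R}}.
\end{equation}
Let $\mathcal C$ be the set of Bernstein functions with $\varphi(1)=1$, with the topology of locally uniform convergence. Its elements correspond bijectively to the probability measures $b\delta_0+(1-e^{-r})\nu(dr)+a\delta_\infty$ on $[0,\infty]$. Both $\varphi(u)$ and $\varphi^\sharp(u)$ are integrals of continuous functions against this measure. So $\mathcal C$ is compact, and $\varphi\mapsto\varphi^\sharp(u)$ is continuous on it.

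By Lemma \ref{shape}(ii) we can choose $\varphi_\beta\in\mathcal C$ such that $\Phi(u\beta)/\Phi(\beta)-\varphi_\beta(u)\to0$ as $\beta\to\infty$, locally uniformly in $u$. Put $\Psi(\beta)=\Phi(\beta)\varphi_\beta^\sharp(1)$. By (\ref{sharp}) we have $\Psi\leq2\Phi$, and for each fixed $R$,
\begin{equation}\label{psi}
\Psi(\beta)\leq(1+o(1))\frac{\Phi(R\beta)}{1-e^{-R}}\qquad(\beta\to\infty).
\end{equation}
By Lemma \ref{shape}(i), the least concave majorant of $\Psi$ is finite and is $o(\beta)$. So it equals $\chi^\sharp$ for a Bernstein function $\chi$ with no linear term. A constant term does not affect the class of an unbounded function, so it suffices to prove that $\chi/\Phi\to1$.

Let $\beta_n\to\infty$. By compactness we may assume that $\varphi_{\beta_n}$ converges to some $\varphi\in\mathcal C$, with coefficients $a,b$ as in (\ref{bern}). Put
$$\Phi_n(u)=\Phi(u\beta_n)/\Phi(\beta_n),\qquad\Psi_n(u)=\Psi(u\beta_n)/\Phi(\beta_n).$$
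We estimate $\Psi_n(u_n)$ in three cases.

If $u_n\to u\in(0,\infty)$, then $\varphi_{u_n\beta_n}\to\varphi(u\,\cdot)/\varphi(u)$, and so $\Psi_n(u_n)\to\varphi^\sharp(u)$.

If $u_n\to0$, then $\limsup_n\Psi_n(u_n)\leq a$. This is clear along subsequences where $u_n\beta_n$ is bounded. Along those where $u_n\beta_n\to\infty$, (\ref{psi}) and the monotonicity of $\Phi_n$ bound the upper limit by $\varphi(v)/(1-e^{-R})$ for every $v>0$. Let $v\to0$ and $R\to\infty$.

If $u_n\to\infty$, then $\limsup_n\Psi_n(u_n)/u_n\leq b$. Indeed, Lemma \ref{shape}(iii) gives $\limsup_n\Phi_n(Ru_n)/(Ru_n)\leq\varphi(v)/v$ for every $v>0$. Use (\ref{psi}), and let $v\to\infty$ and $R\to0$.

Now let $p+qu$ be an affine majorant of $\varphi^\sharp$, so that $p\geq a$ and $q\geq b$, and let $\delta>0$. The three cases show that for all large $n$,
$$\Psi_n(u)\leq p+qu+\delta(1+u)\qquad\text{for all }u>0.$$
The least concave majorant of $\Psi_n$ is $\chi^\sharp(u\beta_n)/\Phi(\beta_n)$, and it obeys the same bound. Since $\varphi^\sharp$ is the infimum of its affine majorants and $\Psi_n\to\varphi^\sharp$ pointwise, these concave majorants converge pointwise to $\varphi^\sharp$. They are eventually dominated by a multiple of $1+u$. The integral formula in (\ref{sharp}) now gives $\chi(\beta_n)/\Phi(\beta_n)\to\varphi(1)=1$. \qed

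\section{Amalgamation}

By Proposition \ref{morph}, two systems can be amalgamated over a non-zero morphism only if their index functions agree. This often separates $\E$ from $\E^\lambda$, but not when, for example, $\Phi_\E(\beta)$ is asymptotic to $\beta/\log\beta$. A direct argument with asymptotic units covers all cases, including non-linear changes of time.

\begin{defn}
Let $f:[0,a]\to[0,b]$ be an increasing homeomorphism. A bounded operator $W:\E_a\to\E_b$ is a time change over $f$ if for every $t\in(0,a)$ it is the tensor product of an operator $\E_t\to\E_{f(t)}$ and an operator $\E_{a-t}\to\E_{b-f(t)}$.
\end{defn}

Adjoints, compositions and tensor products of time changes are time changes. So is the partial isometry in the polar decomposition of a time change. Along any partition of $[0,a]$ into intervals $I$, a non-zero time change is a tensor product of time changes $W_I:\E_{|I|}\to\E_{|f(I)|}$, as one sees by applying slice maps. We call these its pieces. They are unique up to scalars.

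\begin{thm}\label{time}
If $\E$ admits a non-zero time change over a homeomorphism other than the identity, then $\E$ is spatial.
\end{thm}
Proof: Fix an asymptotic unit $x$. For a contraction $W:\E_s\to\E_t$ put
$$c(W)=|\langle x_t,Wx_s\rangle|,\qquad e(W)=\sqrt{1-c(W)}.$$
If $W':\E_t\to\E_r$ is another contraction, then
\begin{equation}\label{tri}
e(W'W)\leq e(W')+e(W).
\end{equation}
To see this, extend $Wx_s$ and $W'^*x_r$ to unit vectors of $\E_t\oplus\C\oplus\C$, using a different extra summand for each, and apply the triangle inequality for $d$ through $x_t$. Also, by Lemma \ref{asym}(ii), for tensor products of at most three contractions,
\begin{equation}\label{ten}
c\Big(\bigotimes_iW_i\Big)-\prod_ic(W_i)\to0
\end{equation}
uniformly as the total lengths of source and target tend to $0$.

Let $W:\E_a\to\E_b$ be the given time change, over $f$. Passing to a piece, and to the adjoint if necessary, we may assume that $b=\lambda a$ with $\lambda>1$. We may also assume that $W$ is a partial isometry, and we normalize its pieces to have norm one. Choose a unit vector $\xi$ with $\|W\xi\|=1$. For an interval $I$ let $P_I$ be the projection which acts as $|x_{|I|}\rangle\langle x_{|I|}|$ on the factor belonging to $I$. Lemma \ref{asym}(iii), applied to $\xi$ and to $W\xi$, gives
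$$c(W_I)=\|P_{f(I)}WP_I\|\geq\|P_{f(I)}WP_I\xi\|\to1$$
uniformly as $|I|\to0$.

In every partition of $[0,a]$ some interval satisfies $|f(I)|\geq\lambda|I|$. So there are contractive time changes $U:\E_r\to\E_{r+h}$ with $h\geq(\lambda-1)r$ and with $h$ and $e(U)$ as small as we please. Fix an integer $n\geq2/(\lambda-1)$ and put $\rho=nh/2\geq r$. Composing the maps
$$U\otimes1:\E_{\rho+jh}\to\E_{\rho+(j+1)h},\qquad0\leq j<n,$$
gives a contractive time change $V:\E_\rho\to\E_{3\rho}$. By (\ref{tri}) and (\ref{ten}) we can choose $U$ so that $e(V)\leq0.1$, and so that the error in (\ref{ten}) is at most $0.02$ for all lengths up to $3\rho$.

We now construct contractive time changes
$$Y_k:\E_{s_k}\to\E_{3\rho},\qquad s_k\leq3\rho\,2^{-k},\qquad e(Y_k)\leq1/2.$$
Let $Y_0$ be the identity. Given $Y_k$, cut the target into three intervals of length $\rho$, and write $Y_k=W_1\otimes W_2\otimes W_3$ with contractive pieces. As $c(Y_k)\geq3/4$, we have $c(W_1)c(W_2)c(W_3)\geq0.73$. At least two pieces have sources of length at most $s_k/2$. One of these two, say $W_i$, has $c(W_i)\geq\sqrt{0.73}>0.85$, and hence $e(W_i)<0.4$. By (\ref{tri}), $Y_{k+1}=VW_i$ has the required properties.

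The vectors $y_k=Y_kx_{s_k}$ lie in the unit ball of $\E_{3\rho}$ and satisfy $|\langle x_{3\rho},y_k\rangle|\geq3/4$. Let $0<t<3\rho$. The operator $Y_k$ factorizes at the point of $(0,s_k)$ which corresponds to $t$. Since $s_k\to0$, Lemma \ref{asym}(ii) shows that the distance from $y_k$ to the elementary tensors of $\E_t\otimes\E_{3\rho-t}$ tends to $0$. So any weak cluster point of $(y_k)$ is decomposable, and $\E$ is spatial. \qed

\medskip
We finish with the consequences for type III. The last part answers Powers' question for semigroups without units.

\begin{thm}
Let $\E$ be an Arveson system of type III.
\begin{enumerate}
\item There is no non-zero morphism $\E^{\otimes m}\to\E^{\otimes n}$ for $m\neq n$, and none $\E^\lambda\to\E^\mu$ for $\lambda\neq\mu$.
\item Let $\alpha$ be an $E_0$-semigroup of $\B(K)$ with system $\E$, and let $f$ be a homeomorphism of $[0,\infty)$. If a unitary $U$ satisfies $U\alpha_t(\B(K))U^*=\alpha_{f(t)}(\B(K))$ for all $t$, then $f$ is the identity.
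\item Let
$$\tau_t\begin{pmatrix}X&Y\\Z&W\end{pmatrix}=\begin{pmatrix}\tau^1_t(X)&\eta_t(Y)\\\eta_t(Z^*)^*&\tau^2_t(W)\end{pmatrix}$$
be a quantum Markov semigroup of $\B(H_1\oplus H_2)$, where $\tau^1$ has system $\E$ and $\tau^2$ has system $\F$. Let $\G=\E\otimes_D\F$ be the system of $\tau$. Then
$$\Phi_\G\simeq\Phi_\F\simeq\Phi_\E,\qquad\Phi_{\E\otimes\F}\simeq2\Phi_\E.$$
There is no non-zero morphism between $\G$ and $\E\otimes\F$. In particular they are not isomorphic.
\end{enumerate}
\end{thm}
Proof: By Theorem \ref{faith}, $\Phi_\E$ is unbounded, so $m\Phi_\E\not\simeq n\Phi_\E$ for $m\neq n$. The first half of (1) follows from Theorem \ref{add} and Proposition \ref{morph}. The operators of a morphism $\E^\lambda\to\E^\mu$ are time changes over $t\mapsto\mu t/\lambda$, so the second half follows from Theorem \ref{time}.

In (2), regard $U$ as a map from $\E_t\otimes K$ to $\E_{f(t)}\otimes K$. It carries $1\otimes\B(K)$ onto $1\otimes\B(K)$, so $U=W_t\otimes U_t$ with unitary factors. Comparing these factorizations for $t<a$ shows that $W_a$ is a time change over $f|_{[0,a]}$. Now apply Theorem \ref{time} for each $a$.

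In (3), the system of $\tau$ is an amalgamated product of $\E$ and $\F$ by \cite[Theorems 13 and 19]{BM}, and so it contains both as subsystems. Proposition \ref{morph} gives $\Phi_\G\simeq\Phi_\E\simeq\Phi_\F$, and Theorem \ref{add} gives $\Phi_{\E\otimes\F}\simeq2\Phi_\E$. As $2\Phi_\E\not\simeq\Phi_\E$, Proposition \ref{morph} excludes a non-zero morphism between $\G$ and $\E\otimes\F$. \qed

\end{document}
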